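\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\SW}{\mathcal S_W}
\newcommand{\tr}{\operatorname{tr}}

\numberwithin{equation}{section}

\begin{document}

\title[The matrix $A_2$ bound with any number of parameters]
{On the matrix $A_2$ bound for singular integrals with any number of parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{42B20, 42B25}
\keywords{Matrix weight, multi-parameter singular integral, dyadic square function, $A_2$ characteristic}

\begin{abstract}
We study how the norm of a $d$-parameter singular integral on $L^2(W)$ depends on the rectangular $A_2$ characteristic of the matrix weight $W$. For paraproduct free Journ\'e operators and for tensor products of Calder\'on--Zygmund operators we bound this norm by $[W]_{A_2}^{3/2}$ times a power of $\log(e[W]_{A_2})$, for every $d$. The upper and lower estimates for the $d$-parameter dyadic square function hold with the exponents $1$ and $1/2$, again up to logarithms. All three exponents are optimal, and they coincide with the one-parameter ones.
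\end{abstract}

\maketitle

\section{Introduction and statement of the results}\label{S:intro}

The $d$-fold Hilbert transform acts on functions on $\R^d$ by
$$
\mathbf Hf(x)=\frac1{\pi^d}\,\mathrm{p.v.}\int_{\R^d}\frac{f(y)}{(x_1-y_1)\cdots(x_d-y_d)}\,dy .
$$
It is the model example of a $d$-parameter singular integral, and its natural geometry is that of rectangles, that is, products of $d$ bounded intervals. The average of a function $f$ over a rectangle $R$ will be denoted by $f_R$.

A matrix weight is a function $W$ on $\R^d$ with values in the positive definite $n\times n$ matrices such that $W$ and $\Sigma=W^{-1}$ are locally integrable. For $f\colon\R^d\to\C^n$ we put $\|f\|_{L^2(W)}^2=\int\langle Wf,f\rangle$. The $A_2$ characteristic of $W$ is
$$
K=[W]_{A_2}=\sup_R\big\|(W_R)^{1/2}(\Sigma_R)^{1/2}\big\|^2,
$$
with $R$ running over all rectangles. The $A_2$ problem for an operator $T$ asks for which exponents $s$ one has
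\begin{equation}\label{E:problem}
\|T\|_{L^2(W)\to L^2(W)}\le CK^s
\end{equation}
with $C$ independent of $W$.

For $d=1$ the answer is known. If $n=1$, every Calder\'on--Zygmund operator satisfies~\eqref{E:problem} with $s=1$ by the theorem of Hyt\"onen~\cite{H}. For matrix weights, the boundedness of the Hilbert transform is due to Treil and Volberg~\cite{TV}. Bickel, Petermichl and Wick~\cite{BPW} obtained the bound $K^{3/2}\log(eK)$, and Nazarov, Petermichl, Treil and Volberg~\cite{NPTV} proved~\eqref{E:problem} with $s=3/2$ for all Calder\'on--Zygmund operators. Domelevo, Petermichl, Treil and Volberg~\cite{DPTV} then showed that $3/2$ cannot be improved when $n\ge2$.

With several parameters the quantitative theory is far less complete. Scalar weighted estimates go back to R.~Fefferman and Stein~\cite{FS} and R.~Fefferman~\cite{F}; explicit, non-sharp powers of $K$ were obtained by Barron and Pipher~\cite{BP}. The matrix theory was started by Domelevo, Kakaroumpas, Petermichl and Soler i Gibert~\cite{DKPS}. They proved~\eqref{E:problem} with $s=5$ for all bi-parameter Journ\'e operators, and somewhat better estimates for paraproduct free ones, and they did not expect their exponents to be optimal. For $\mathbf H$ one can apply the one-parameter theorems in each variable in turn. This gives $s=3d/2$, and $s=d$ for scalar weights. In the related problem for the scalar strong maximal operator, Lerner~\cite{L} has shown that the one-parameter bound fails by at least a factor $\sqrt{\log K}$, while Ombrosi and Rey~\cite{OR} have lowered the exponent given by iteration, in the plane from $2$ to $7/4$. This leaves the following question.

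\begin{question}\label{Q:question}
Let $n\ge2$. What is the infimum of the exponents $s$ for which $\mathbf H$ satisfies~\eqref{E:problem}? Does it grow with the number of parameters?
\end{question}

We show that this infimum equals $3/2$ for every $d$. To state the result in full we need some dyadic notation.

Let $\D$ be the family of rectangles $R=R_1\times\dots\times R_d$ whose sides belong to $d$ given dyadic grids of the line. For an interval $I$ with halves $I_\pm$ we set $r_I=\chi_{I_+}-\chi_{I_-}$ and $h_I=|I|^{-1/2}r_I$. Further, $h_R=h_{R_1}\otimes\dots\otimes h_{R_d}$ and $(f,h_R)=\int fh_R$. The weighted square function is
$$
\SW f(x)=\Big(\sum_{R\in\D}\big|W(x)^{1/2}(f,h_R)\big|^2\,\frac{\chi_R(x)}{|R|}\Big)^{1/2}.
$$
For $d=1$ its norm is at most linear in $K$, by a theorem of Hyt\"onen, Petermichl and Volberg~\cite{HPV}.

A cancellative shift is an operator of the form
\begin{equation}\label{E:shift}
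f\mapsto\sum_{L\in\D}\ \sum_{I,J\subset L}a_{IJL}\,(f,h_I)\,h_J,\qquad |a_{IJL}|\le\frac{\sqrt{|I||J|}}{|L|},
\end{equation}
where $I,J\in\D$ are subject to $|I_i|=2^{-k_i}|L_i|$ and $|J_i|=2^{-l_i}|L_i|$, with fixed nonnegative integers $k_i,l_i$. By the representation theorem of Martikainen~\cite{Ma} (for $d=2$) and Ou~\cite{O} (for all $d$), the bilinear form of a Journ\'e operator is an average, over random grids, of series of cancellative shifts and paraproduct terms with summable coefficients. The operator is called paraproduct free if only cancellative shifts occur. By a Calder\'on--Zygmund operator we mean an operator bounded on $L^2(\R)$ with a standard H\"older continuous kernel.

\begin{theorem}\label{T:main}
For every $d\ge1$ there is a number $\alpha=\alpha(d)$ such that the following holds for all $n\ge1$ and all $n\times n$ matrix weights $W$ on $\R^d$ with $K=[W]_{A_2}<\infty$.

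\textup{(i)} If $T$ is a paraproduct free $d$-parameter Journ\'e operator, or a tensor product of $d$ Calder\'on--Zygmund operators, then
$$
\|T\|_{L^2(W)\to L^2(W)}\le C_{T,n}\,K^{3/2}\log^\alpha(eK).
$$

\textup{(ii)} For every grid $\D$ and every $f\in L^2(\R^d;\C^n)$,
\begin{align*}
\|\SW f\|_{L^2}&\le C_{d,n}\,K\log^\alpha(eK)\,\|f\|_{L^2(W)},\\
\|f\|_{L^2(W)}&\le C_{d,n}\,K^{1/2}\log^\alpha(eK)\,\|\SW f\|_{L^2}.
\end{align*}

If $n\ge2$, none of the exponents $3/2$, $1$ and $1/2$ can be decreased, the first one not even for $T=\mathbf H$.
\end{theorem}

All the upper bounds come from one embedding theorem. For a vector $x$ and a positive definite matrix $B$ let
$$
\Phi(x,B)=\langle B^{-1}x,x\rangle=\sup_{e\ne0}\frac{|\langle x,e\rangle|^2}{\langle Be,e\rangle};
$$
this is a convex function of $(x,B)$. For $S\subset[d]=\{1,\dots,d\}$ we write $x_S=(x_i)_{i\in S}$ and $R_S=\prod_{i\in S}R_i$, so that $R=R_S\times R_{S^c}$, and we define
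$$
\Delta^S_Rf=\frac1{|R|}\int_Rf(x)\prod_{i\in S}r_{R_i}(x_i)\,dx,\qquad \Delta_Rf=\Delta_R^{[d]}f,
$$
$$
\HH_S(f,\Sigma)=\sum_{R_S}|R_S|\int\sup_{R_{S^c}\ni z}\Phi(\Delta_R^Sf,\Sigma_R)\,dz .
$$
Here $R\in\D$, and a product over the empty set of coordinates is a single point of measure one. Thus $\HH_S$ is a square function in the variables from $S$ and a maximal function in the others.

\begin{theorem}\label{T:embedding}
There is $\alpha=\alpha(d)$ such that, for all $S\subset[d]$ and $f\in L^2(W)$,
$$
\HH_S(f,\Sigma)\le C_{d,n}\,K\log^\alpha(eK)\,\|f\|^2_{L^2(W)}.
$$
\end{theorem}

Passing from estimates of square function type to the exponent $3/2$ is the one-parameter strategy of \cite{TV}, \cite{PP} and~\cite{BPW}. The difficulty in several parameters is to pay the factor $K$ in Theorem~\ref{T:embedding} only once, and not once for each variable. We first show that $\HH_S$ is bounded by $\HH_\emptyset$ at the cost of one power of $\log^2(eK)$ per variable. This step is a weighted dyadic relative of Merryfield's lemma~\cite{Me}, and it uses the concavity of the determinant as in~\cite{TV}. We then bound $\HH_\emptyset$ by the Cauchy--Schwarz inequality with a logarithmic bump, in the spirit of P\'erez~\cite{Pz}. The bump is built from the rectangles at which the supremum is attained, by a combinatorial lemma that involves no weights.

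\begin{remark}
Both theorems remain true on $\R^{m_1}\times\dots\times\R^{m_d}$, with products of cubes as rectangles. Indeed, halving the sides of each cube one after another turns a grid of cubes into a binary grid of boxes, and this is all that the proof of Theorem~\ref{T:embedding} needs. The characteristic over products of such boxes is at most $4^{m_1+\dots+m_d}K$. A Haar function of a cube is a signed sum of Haar functions of boxes which partition the cube, so the estimate for cubes follows by the convexity of $\Phi$.
\end{remark}

\begin{remark}
We do not determine the best value of $\alpha$, and we do not claim that $3/2$ is optimal for $n=1$. Journ\'e operators whose representation contains general partial paraproducts are not covered.
\end{remark}

\section{Proof of Theorem~\ref{T:main}}\label{S:main}

In this section we derive Theorem~\ref{T:main} from Theorem~\ref{T:embedding}. From now on, $C$ stands for constants depending only on $d$ and $n$. Jensen's inequality and the definition of $K$ give
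\begin{equation}\label{E:A2}
(\Sigma_R)^{-1}\le W_R\le K(\Sigma_R)^{-1}
\end{equation}
for every rectangle $R$. The same holds with $W$ and $\Sigma$ interchanged, and so does Theorem~\ref{T:embedding}.

\begin{proof}[Proof of Theorem~\ref{T:main}]
We begin with (ii). Since $(f,h_R)=|R|^{1/2}\Delta_Rf$, inequality~\eqref{E:A2} yields
$$
\|\SW f\|_{L^2}^2=\sum_R|R|\,\langle W_R\Delta_Rf,\Delta_Rf\rangle\le K\,\HH_{[d]}(f,\Sigma),
$$
which proves the first estimate. If $g$ is bounded and compactly supported, then
$$
\Big|\int\langle f,g\rangle\Big|\le\sum_R|R|\,|\langle\Delta_Rf,\Delta_Rg\rangle|\le\|\SW f\|_{L^2}\,\HH_{[d]}(g,W)^{1/2}.
$$
The second estimate follows from Theorem~\ref{T:embedding} and the duality between $L^2(W)$ and $L^2(\Sigma)$.

To prove (i), split $[d]$ into three disjoint, possibly empty, sets $P$, $S$ and $S'$. Consider the form
\begin{equation}\label{E:model}
\mathcal B(f,g)=\sum_{L,I,J}\sum_Q\frac{|I||J|}{|L|}\,|b_Q|\,|Q|^{1/2}\,
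\big|\big\langle\Delta^{P\cup S}_{I\times Q}f,\ \Delta^{P\cup S'}_{J\times Q}g\big\rangle\big| .
\end{equation}
Here $L,I,J$ are dyadic rectangles in the variables from $P$, related as in~\eqref{E:shift}, and $Q$ is a dyadic rectangle in the remaining variables. The numbers $b_Q$ satisfy $\sum_{Q\subset U}|b_Q|^2\le|U|$ for all measurable sets $U$.

A cancellative shift is dominated by~\eqref{E:model} with $P=[d]$. By Hyt\"onen's representation theorem~\cite{H}, a Calder\'on--Zygmund operator is an average of series, with summable coefficients, of one-parameter cancellative shifts, paraproducts $f\mapsto\sum_Ib_If_Ih_I$ with $\sum_{I\subset U}|b_I|^2\le|U|$, and adjoints of such paraproducts. A tensor product of $d$ operators of these three kinds is dominated by~\eqref{E:model}, where $P$, $S'$ and $S$ collect the variables of the respective kind. (A product of one-parameter Carleson sequences satisfies the above condition on $b_Q$ by Fubini's theorem.) The representations hold on finite sums of tensor products of test functions, which are dense in $L^2(W)$ and in $L^2(\Sigma)$. It is therefore enough to bound $\mathcal B(f,g)$ uniformly.

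For vectors $x,y$ and positive definite matrices $A,B$ we have
$$
|\langle x,y\rangle|^2\le\Phi(x,A)\,\Phi(y,B)\,\tr(AB).
$$
Moreover, for fixed $L$ and $Q$,
$$
\sum_{I,J}\frac{|I||J|}{|L|^2}\tr(\Sigma_{I\times Q}W_{J\times Q})=\tr(\Sigma_{L\times Q}W_{L\times Q})\le nK.
$$
Each of $I$ and $J$ determines $L$. Hence the Cauchy--Schwarz inequality, first in $(I,J)$ and then in $L$, gives
$$
\mathcal B(f,g)\le(nK)^{1/2}\sum_Q|b_Q|\,|Q|^{1/2}(\xi_Q\zeta_Q)^{1/2},
$$
where
$$
\xi_Q=\sum_I|I|\,\Phi(\Delta^{P\cup S}_{I\times Q}f,\Sigma_{I\times Q}),\qquad
\zeta_Q=\sum_J|J|\,\Phi(\Delta^{P\cup S'}_{J\times Q}g,W_{J\times Q}).
$$
The duality of dyadic product $H^1$ and BMO (see~\cite{Be}; the proof is the same for any number of parameters) states that
$$
\sum_Q|b_Q|\,|Q|^{1/2}\lambda_Q\le C\int\Big(\sum_{Q\ni z}\lambda_Q^2\Big)^{1/2}dz
$$
for all $\lambda_Q\ge0$. At each point $z$,
$$
\sum_{Q\ni z}\xi_Q\zeta_Q\le\Big(\sum_{Q_S\ni z_S}\ \sup_{Q_{S'}\ni z_{S'}}\xi_Q\Big)\Big(\sum_{Q_{S'}\ni z_{S'}}\ \sup_{Q_S\ni z_S}\zeta_Q\Big),
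$$
and the integrals of the two factors do not exceed $\HH_{P\cup S}(f,\Sigma)$ and $\HH_{P\cup S'}(g,W)$. By Theorem~\ref{T:embedding},
$$
\mathcal B(f,g)\le CK^{3/2}\log^\alpha(eK)\,\|f\|_{L^2(W)}\|g\|_{L^2(\Sigma)},
$$
and (i) is proved.

It remains to verify optimality. By \cite[Theorem~1.1]{DPTV}, for every large $K$ there is a $2\times2$ weight on the line, of characteristic at most $K$, for which the Hilbert transform has norm at least $cK^{3/2}$, with an absolute constant $c>0$. Add an identity block if $n>2$, regard this weight as a function of $x_1$ on $\R^d$, and test $\mathbf H$ on tensor products. This shows that $3/2$ cannot be decreased.

Next, by~\cite{Pe}, $\mathbf H$ is a constant multiple of an average over grids of the $d$-fold tensor product $V$ of the shifts $h_I\mapsto2^{-1/2}(h_{I_-}-h_{I_+})$. Since $W_R$ is the mean of the averages of $W$ over the $2^d$ children of $R$, we have $\|\SW Vf\|_{L^2}=\|\SW f\|_{L^2}$. If one of the exponents in (ii) could be decreased, then $V$, and with it $\mathbf H$, would satisfy~\eqref{E:problem} for some $s<3/2$. We have just seen that this is impossible.
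\end{proof}

\section{Proof of Theorem~\ref{T:embedding}}\label{S:embedding}

We first pass to a finite model. Identifying $\C^n$ with $\R^{2n}$, we may assume that $f$ and $\Sigma$ are real. By monotone convergence it suffices to consider finitely many generations of each grid, and then one rectangle of the top generation at a time. We rescale this rectangle to $[0,1)^d$ and choose $N$ so that all sides involved are longer than $2^{-N}$. Now replace $f$ and $\Sigma$ by their averages over the dyadic cubes of side $2^{-N}$, and $W$ by the inverse of the new $\Sigma$. By Jensen's inequality this preserves~\eqref{E:A2} for dyadic rectangles and does not increase $\|f\|_{L^2(W)}^2=\int\Phi(f,\Sigma)$.

Accordingly, all functions in this section are constant on the dyadic cubes of side $2^{-N}$. All intervals are dyadic subintervals of $[0,1)$ of length at least $2^{-N}$, and rectangles are products of such intervals. An interval $I$ of length $2^{-N}$ is called minimal. For such an interval we redefine $r_I=\chi_I$ and we declare $I$ to be its own only child; this only adds nonnegative terms to $\HH_S$. The children of a rectangle are the products of children of its sides. We write $M\varphi(x)=\max_{R\ni x}|\varphi|_R$. By Doob's inequality in each variable, $\|M\varphi\|_{L^2}\le2^d\|\varphi\|_{L^2}$.

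Theorem~\ref{T:embedding} will follow from the two estimates
\begin{align}
\HH_S(f,\Sigma)&\le C\log^{2d}(eK)\,\HH_\emptyset(f,\Sigma),\label{E:first}\\
\HH_\emptyset(f,\Sigma)&\le CK\log^{\gamma+4}(eK)\int\Phi(f,\Sigma),\label{E:second}
\end{align}
where $\gamma$ depends only on $d$.

The function $\Phi$ is linear along rays, so for~\eqref{E:first} we need a strictly convex substitute. Given $0<\delta\le1/2$, set
$$
F(B)=(\det B)^{\frac{\delta}{2n}}\,B^{1-\delta},\qquad\Psi(x,B)=\langle F(B)^{-1}x,x\rangle,\qquad\beta=\frac{200n}\delta .
$$

\begin{lemma}\label{L:convex}
Let $B_\pm$ be positive definite, $B=\frac12(B_++B_-)$ and $x_\pm=x\pm a$. Write $\Psi(x_\pm,B_\pm)=\bar\Psi\pm D$ and $J=\bar\Psi-\Psi(x,B)$. Then
$$
\Psi(a,B)\le\beta J\qquad\text{and}\qquad D^2\le\beta J\bar\Psi .
$$
\end{lemma}

\begin{proof}
Let $1\pm\lambda_j$ be the eigenvalues of $B^{-1/2}B_\pm B^{-1/2}$, let $\varepsilon=\max_j|\lambda_j|<1$, and put $G_\pm=F(B)^{-1/2}F(B_\pm)F(B)^{-1/2}$. The function $t^{1-\delta}$ is operator monotone and operator concave. Monotonicity and $(1-\varepsilon)B\le B_\pm\le(1+\varepsilon)B$ give $\|G_\pm-\mathrm{Id}\|\le\varepsilon$.

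Let $t_\pm=(\det B_\pm/\det B)^{1/(2n)}$ and $t=\frac12(t_++t_-)$. By the inequality between the geometric and arithmetic means,
$$
t\le\frac1{2n}\sum_j\Big(\sqrt{1+\lambda_j}+\sqrt{1-\lambda_j}\Big)\le1-\frac{\varepsilon^2}{8n}.
$$
By concavity,
$$
\frac12\sum_\pm t_\pm^\delta B_\pm^{1-\delta}=t\sum_\pm\frac{t_\pm}{2t}\Big(\frac{B_\pm}{t_\pm}\Big)^{1-\delta}\le t^\delta B^{1-\delta}.
$$
Therefore $\frac12(G_++G_-)\le(1-\varepsilon^2/\tau)\,\mathrm{Id}$, where $\tau=8n/\delta\ge16$.

Replace the vectors $x$, $a$, $x_\pm$ by their images under $F(B)^{-1/2}$. Then $\Psi(x,B)$ becomes $|x|^2$, $\Psi(a,B)$ becomes $|a|^2$, and
$$
\bar\Psi\pm D=e_\pm+2\langle x_\pm,x\rangle-\langle G_\pm x,x\rangle,\qquad e_\pm=\big|G_\pm^{-1/2}(x_\pm-G_\pm x)\big|^2 .
$$
Averaging these two identities, we get $J\ge\frac12(e_++e_-)+\varepsilon^2|x|^2/\tau$. Consequently,
$$
|a|\le|x_+-G_+x|+\varepsilon|x|\le2\sqrt J+\sqrt{\tau J}\le\tfrac32\sqrt{\tau J}.
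$$
Subtracting them, and using $J\le\bar\Psi$ and $|x|^2\le\bar\Psi$, we get
$$
|D|\le J+2|a||x|+\varepsilon|x|^2\le5\sqrt{\tau J\bar\Psi}.
$$
Since $\beta=25\tau$, the lemma follows.
\end{proof}

In the next two lemmas $\Sigma$ is an arbitrary positive definite function, with no $A_2$ assumption, and $g$ is a real-valued function. We denote by $\bar\Psi_R$ the mean of $\Psi(f_{R'},\Sigma_{R'})$ over the children $R'$ of $R$.

\begin{lemma}\label{L:one}
Let $d=1$, $\theta=1-\frac1{18\beta}$ and $Z=\sum_I\bar\Psi_I(\Delta_Ig)^2\chi_I$. Then
\begin{equation}\label{E:one_sum}
\sum_I|I|\,\Psi(\Delta_If,\Sigma_I)\,g_I^2\le7\beta^2\int Z,
\end{equation}
and for every interval $I_0$,
\begin{equation}\label{E:one_sup}
\Psi(f_{I_0},\Sigma_{I_0})\,g_{I_0}^2\le3\beta\big((Z^\theta)_{I_0}\big)^{1/\theta}.
\end{equation}
\end{lemma}

\begin{proof}
For $I\subset I_0$ put
$$
U_I=\Psi(f_I,\Sigma_I)g_I^2+3\beta\sum_{I\subsetneq I'\subset I_0}\bar\Psi_{I'}(\Delta_{I'}g)^2 .
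$$
If $I$ is minimal, then $U_I\le3\beta Z$ on $I$. Let $I$ be not minimal. We use the notation of Lemma~\ref{L:convex} with $x_\pm=f_{I_\pm}$ and $B_\pm=\Sigma_{I_\pm}$, and we set
$$
y=g_I,\qquad\eta=\Delta_Ig,\qquad\Gamma=\tfrac12Jy^2+\beta\bar\Psi\eta^2 .
$$
Expanding $(\bar\Psi\pm D)(y\pm\eta)^2$, we find that $U_{I_\pm}=\bar U\pm\mu$, where
$$
\bar U=U_I+Jy^2+2Dy\eta+(3\beta+1)\bar\Psi\eta^2,\qquad\mu=D(y^2+\eta^2)+2\bar\Psi y\eta .
$$
By Lemma~\ref{L:convex}, $2|Dy\eta|\le\frac12Jy^2+2\beta\bar\Psi\eta^2$. Hence
\begin{equation}\label{E:drift}
\bar U\ge U_I+\Gamma .
\end{equation}
The same lemma gives $\Psi(\Delta_If,\Sigma_I)y^2\le2\beta\Gamma$. Take $I_0=[0,1)$, multiply~\eqref{E:drift} by $|I|$ and sum. The sum telescopes, and the intervals which are not minimal contribute at most $6\beta^2\int Z$ to the left-hand side of~\eqref{E:one_sum}. The minimal ones contribute at most $\int Z$.

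To prove~\eqref{E:one_sup}, note that $\Gamma\le\bar U$ and $\bar\Psi y^2\le2\bar U$ by~\eqref{E:drift}, and that $|D|\le\bar\Psi$. Thus
$$
|\mu|\le\sqrt{\beta\,Jy^2\,\bar\Psi y^2}+\bar\Psi\eta^2+2\sqrt{\bar\Psi y^2\,\bar\Psi\eta^2}\le3\sqrt{\beta\Gamma\bar U}.
$$
For $|t|\le1$ we have $\frac12\big((1+t)^\theta+(1-t)^\theta\big)\ge1-(1-\theta)t^2$. Indeed, the nonconstant Taylor coefficients of the left-hand side are nonpositive, and their sum is $2^{\theta-1}-1\ge\theta-1$. If $\bar U>0$, it follows that
$$
\tfrac12\big(U_{I_+}^\theta+U_{I_-}^\theta\big)\ge\bar U^\theta\Big(1-\frac\Gamma{2\bar U}\Big)\ge(\bar U-\Gamma)^\theta\ge U_I^\theta .
$$
If $\bar U=0$, then $U_I=0$ and the resulting inequality is trivial. Iterating from $I_0$ down to the minimal intervals, we obtain~\eqref{E:one_sup}.
\end{proof}

The quantities on the right-hand sides of Lemma~\ref{L:one} have the same form as those on the left, so the lemma can be applied in one variable after another.

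\begin{lemma}\label{L:many}
For every $d\geq 0$ and $S\subset[d]$,
$$
\sum_{R_S}|R_S|\int\max_{R_{S^c}\ni z}\Psi(\Delta^S_Rf,\Sigma_R)\,g_R^2\,dz
\le C\beta^{2d}\sum_R|R|\,\bar\Psi_R\,(\Delta_Rg)^2 .
$$
\end{lemma}

\begin{proof}
For $d=0$ there is nothing to prove. Let $d\ge1$, and write $x=(x_1,x')$ and $R=I\times Q$. The symbols $f_I$ and $\Delta_If$ now denote functions of $x'$, while $f_Q$ and $\Delta_Qf$ denote functions of $x_1$.

Suppose that $S\ne\emptyset$, say $1\in S$. For each $I$ apply the induction hypothesis to $(\Delta_If,\Sigma_I,g_I)$ and $S\setminus\{1\}$. The left-hand side is then at most
$$
C\beta^{2d-2}\sum_Q|Q|\operatorname*{mean}_{Q'}\sum_I|I|\,\Psi\big(\Delta_I(f_{Q'}),(\Sigma_{Q'})_I\big)\,\big((\Delta_Qg)_I\big)^2,
$$
where $Q'$ runs over the children of $Q$. It remains to apply~\eqref{E:one_sum} to $(f_{Q'},\Sigma_{Q'},\Delta_Qg)$.

Suppose that $S=\emptyset$. Put
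$$
Z^*(x)=\sum_{I\ni x_1}\operatorname*{mean}_{I'}\max_{Q\ni x'}\Psi(f_{I'\times Q},\Sigma_{I'\times Q})\,\big((\Delta_Ig)_Q\big)^2,
$$
where $I'$ runs over the children of $I$. By~\eqref{E:one_sup}, applied to $(f_Q,\Sigma_Q,g_Q)$ for each $Q\ni x'$, the integrand on the left-hand side is at most $3\beta\,\big(M_1((Z^*)^\theta)\big)^{1/\theta}$. Here $M_1$ is the dyadic maximal operator in $x_1$. By Doob's inequality in $L^{1/\theta}$, the left-hand side is at most
$$
3\beta(1-\theta)^{-1/\theta}\int Z^*\le C\beta^2\int Z^* .
$$
Now apply the induction hypothesis to each triple $(f_{I'},\Sigma_{I'},\Delta_Ig)$.
\end{proof}

The functions $\Psi$ and $\Phi$ are comparable only for matrices that are not too far from the identity. We shall therefore use $g$ to cut out regions in which $\Sigma$ stays near a fixed matrix. For positive definite $A$ and $B$, let $\rho(A,B)$ be the least $t\ge1$ such that $t^{-1}A\le B\le tA$. The next lemma is a form of the fact that the space of positive definite matrices has finite Nagata dimension (compare~\cite{LS}). We give a direct proof.

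\begin{lemma}\label{L:round}
There is $\kappa=\kappa(n)\ge1$ such that for every $\Lambda\ge2$ one can find a map $\pi$ of the set of real positive definite $n\times n$ matrices into itself which satisfies, for all $A$,
$$
\rho(A,\pi A)\le\Lambda^\kappa\qquad\text{and}\qquad\#\{\pi B:\rho(A,B)\le\Lambda\}\le\kappa .
$$
\end{lemma}

\begin{proof}
We identify matrices with quadratic forms and use induction on $n$, the case $n=0$ being trivial. Let $\pi'$ and $\kappa'$ correspond to $n-1$, and let $\omega=\Lambda^{\kappa'+3}$. Every positive definite form on $\R^{n-1}\times\R$ can be written uniquely as
$$
q(u,t)=q'(u+tv)+st^2,
$$
where $q'=q(\cdot,0)$, $v\in\R^{n-1}$ and $s=\min_uq(u,1)$. Let $p=\pi'q'$, and let $\tilde s$ be the largest integer power of $\Lambda$ not exceeding $s$. For each pair $(p,\tilde s)$ fix a maximal $1$-separated subset of $\R^{n-1}$ with respect to the norm $(p/(\omega\tilde s))^{1/2}$. Choose a point $\tilde v$ of this set within distance $1$ of $v$, and define
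$$
\pi q(u,t)=p(u+t\tilde v)+\tilde st^2 .
$$
Each of the numbers $p(u+tv)$ and $p(u+t\tilde v)$ is at most twice the other plus $2\omega\tilde st^2$. Hence $\rho(q,\pi q)\le\Lambda^{\kappa'}(2\omega+1)\le\Lambda^{2\kappa'+5}$.

As $q$ ranges over the forms with $\rho(A,q)\le\Lambda$, there are at most $\kappa'$ values of $p$ and at most three values of $\tilde s$. If two such forms $q_1,q_2$ have the same $p$ and $\tilde s$, then
$$
q_1'(v_1-v_2)\le q_1(-v_2,1)\le\Lambda^2q_2(-v_2,1)=\Lambda^2s_2\le\Lambda^3\tilde s,
$$
so that $p(v_1-v_2)\le\omega\tilde s$. The distance between $\tilde v_1$ and $\tilde v_2$ is thus at most $3$, which leaves at most $7^{n-1}$ values of $\tilde v$. We can take $\kappa=\max\{2\kappa'+5,\,3\cdot7^{n-1}\kappa'\}$.
\end{proof}

\begin{proof}[Proof of~\eqref{E:first}]
Let $\Lambda=4nK$ and $\delta=1/(4\log\Lambda)<1/4$, and take $\pi$ from Lemma~\ref{L:round}. Let $A$ run over the finitely many values of $\pi\Sigma(x)$, and let $g^A$ be the characteristic function of $\{x:\pi\Sigma(x)=A\}$. Put
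$$
\Psi^A(x,B)=\Psi(A^{-1/2}x,\,A^{-1/2}BA^{-1/2}).
$$
Lemma~\ref{L:many} holds for $\Psi^A$ as well, and the definition of $F$ shows that
\begin{equation}\label{E:compare}
\rho(A,B)^{-2\delta}\,\Phi(x,B)\le\Psi^A(x,B)\le\rho(A,B)^{2\delta}\,\Phi(x,B).
\end{equation}

If $g^A_R>0$, then $\Sigma_R\ge g^A_R\Lambda^{-\kappa}A$ and $W_R\ge g^A_R\Lambda^{-\kappa}A^{-1}$. For a child $R'$ of $R$ we have $\Sigma_{R'}\le2^d\Sigma_R$ and $W_{R'}\le2^dW_R$. Together with~\eqref{E:A2}, these inequalities give
\begin{equation}\label{E:distance}
\rho(A,\Sigma_R)\le\frac{\Lambda^{\kappa+1}}{g^A_R},\qquad\rho(A,\Sigma_{R'})\le\frac{2^d\Lambda^{\kappa+2}}{g^A_R}.
\end{equation}
The averages over $R$ of $\tr((\Sigma_R)^{-1}\Sigma(x))$ and of $\tr(\Sigma_RW(x))$ are at most $nK$. By Chebyshev's inequality, $\rho(\Sigma_R,\Sigma(x))\le\Lambda$ on at least half of $R$. Hence $g^A_R\ge1/(2\kappa)$ for some $A$. Since $\Lambda^\delta=e^{1/4}$, we conclude from~\eqref{E:compare} and~\eqref{E:distance} that
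$$
\Phi(\Delta^S_Rf,\Sigma_R)\le C\sum_A\Psi^A(\Delta^S_Rf,\Sigma_R)\,(g^A_R)^2 .
$$
Apply Lemma~\ref{L:many} for each $A$, and use~\eqref{E:compare} and~\eqref{E:distance} once more on its right-hand side. This yields
\begin{equation}\label{E:carleson_sum}
\HH_S(f,\Sigma)\le C\log^{2d}(eK)\sum_R|R|\,c_R\,\bar\Phi_R,\qquad
c_R=\sum_{A:\,g^A_R>0}\frac{(\Delta_Rg^A)^2}{(g^A_R)^{3/4}},
\end{equation}
where $\bar\Phi_R$ is the mean of $\Phi(f_{R'},\Sigma_{R'})$ over the children of $R$.

We claim that
\begin{equation}\label{E:carleson}
\sum_{R\subset U}|R|\,c_R\le C|U|
\end{equation}
for every union $U$ of rectangles. For $n=1$ and $\delta=1/2$ we have $\Psi(x,s)=x^2/s^{3/4}$. Use this case of Lemma~\ref{L:many} with $S=[d]$ and with $(g^A\chi_U,\ g^A\chi_U+\varepsilon,\ 1)$ in place of $(f,\Sigma,g)$. As $\Delta_R1=0$ unless all sides of $R$ are minimal, the right-hand side is at most $C\int_Ug^A$. Letting $\varepsilon\to0$ and summing over $A$, we get~\eqref{E:carleson}.

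Finally, let $E_t=\{x:\max_{R\ni x}\Phi(f_R,\Sigma_R)>t\}$. If $\bar\Phi_R>t$, then a child of $R$ lies in $E_t$. Therefore $R$ lies in the set $\{M\chi_{E_t}\ge2^{-d}\}$, whose measure is at most $C|E_t|$. By~\eqref{E:carleson},
$$
\sum_R|R|\,c_R\,\bar\Phi_R=\int_0^\infty\sum_{R:\,\bar\Phi_R>t}|R|\,c_R\,dt\le C\int_0^\infty|E_t|\,dt=C\,\HH_\emptyset(f,\Sigma).
$$
In view of~\eqref{E:carleson_sum}, this proves~\eqref{E:first}.
\end{proof}

We turn to~\eqref{E:second}. A \emph{$\lambda$-packing} of a rectangle $R$ is a family $c=(c_Q)_{Q\subset R}$ of nonnegative numbers such that
$$
\sum_{Q\subset R}c_Q|Q|\,\varphi(Q)\le\lambda\int_R\ \max_{z\in Q\subset R}\varphi(Q)\,dz
$$
for every nonnegative function $\varphi$ of rectangles. Its \emph{count} at a rectangle $Y\subset R$ is $\sum_{Q\supset Y}c_Q$. The count does not decrease when $Y$ shrinks. The count at a point is the count at the cube of side $2^{-N}$ containing that point.

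The family $\mathbf 1_R$, equal to $1$ at $R$ and to $0$ elsewhere, is a $1$-packing. When packings are added, their constants add. If $c$ is a $\lambda$-packing of $R_S$ and $c'$ is a $\lambda'$-packing of $R_{S^c}$, then $(c\otimes c')_Q=c_{Q_S}c'_{Q_{S^c}}$ is a $\lambda\lambda'$-packing of $R$, as one sees by using the two defining inequalities in turn. Its count is the product of the two counts.

Suppose now that a rectangle $R(x)\ni x$ has been selected for each $x\in[0,1)^d$, the selection being constant on the cubes of side $2^{-N}$. For a rectangle $Y$ define the measure
$$
m_Y(E)=\int_{\{x\in E:\,R(x)\supset Y\}}\frac{dx}{|R(x)|}.
$$
Its total mass, which measures the overlap of the selected rectangles at $Y$, can be arbitrarily large. The next lemma says that, however large it is, only a limited mass comes from rectangles with a small count at $Y$.

\begin{lemma}\label{L:rank}
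There is $\gamma=\gamma(d)$ with the following property. For every selection $x\mapsto R(x)$ and every integer $\ell\ge1$ there are $C\ell^\gamma$-packings $c^x$ of $R(x)$ whose counts $\nu^x$ satisfy $\nu^x(Y)\ge1$ for all $Y\subset R(x)$, and
\begin{equation}\label{E:rank}
m_Y\{x:\nu^x(Y)\le t\}\le t
\end{equation}
for all rectangles $Y$ and all $0<t\le2^\ell$.
\end{lemma}

\begin{proof}
For $d=0$ the packing $\mathbf 1_{R(x)}$ has these properties. Let $d\ge1$, and assume the lemma in all lower dimensions. For every $S\subsetneq[d]$ and every fixed $x_{S^c}$, apply it to the selection $x_S\mapsto R_S(x)$. We obtain packings $c^{x,S}$ of $R_S(x)$, with counts $\nu^{x,S}$.

For $S\subsetneq[d]$ and $j=0,\dots,\ell$, let $G(x,S,j)$ be the set of all $u\in[0,1)^d$ such that
$$
R_S(u)\supset R_S(x),\qquad R_{S^c}(u)\subset R_{S^c}(x),\qquad\nu^{u,S}(R_S(x))\le2^j .
$$
For $Q\subset R_{S^c}(x)$ put
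$$
e^{x,S,j}_Q=2^{-j}\int_{\{u\in G(x,S,j):\,R_{S^c}(u)=Q\}}\frac{du}{|R(u)|}.
$$
By~\eqref{E:rank} in the variables from $S$, used with $Y=R_S(x)$ and $t=2^j$,
$$
2^{-j}\int\frac{\chi_{G(x,S,j)}(u)}{|R_S(u)|}\,du_S\le1\qquad\text{for every }u_{S^c}.
$$
Consequently,
\begin{align*}
\sum_Qe^{x,S,j}_Q|Q|\,\varphi(Q)&=2^{-j}\int_{G(x,S,j)}\frac{\varphi(R_{S^c}(u))}{|R_S(u)|}\,du\\
&\le\int_{R_{S^c}(x)}\ \max_{z\in Q\subset R_{S^c}(x)}\varphi(Q)\,dz ,
\end{align*}
that is, $e^{x,S,j}$ is a $1$-packing of $R_{S^c}(x)$. If $Y\subset R(x)$, its count at $Y_{S^c}$ equals $2^{-j}m_Y(G(x,S,j))$.

Let $b=4(\ell+1)^{2^d}$ and
$$
c^x=b\sum_{S\subsetneq[d]}c^{x,S}\otimes\Big(\mathbf 1_{R_{S^c}(x)}+\sum_{j=0}^\ell e^{x,S,j}\Big).
$$
This is a $C\ell^\gamma$-packing of $R(x)$ with $\gamma(d)=\gamma(d-1)+2^d+1$. Its count is
\begin{equation}\label{E:count}
\nu^x(Y)=b\sum_{S\subsetneq[d]}\nu^{x,S}(Y_S)\Big(1+\sum_{j=0}^\ell2^{-j}m_Y(G(x,S,j))\Big)\ge1 .
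\end{equation}

Fix $Y$ and $t\le2^\ell$. If $R(x)\supset Y$ and $\nu^x(Y)\le t$, then $1\le\nu^{x,S}(Y_S)\le2^\ell$ for all $S\subsetneq[d]$. The set of such $x$ therefore splits into at most $(\ell+1)^{2^d}$ classes, on each of which
\begin{equation}\label{E:class}
2^{j_S-1}<\nu^{x,S}(Y_S)\le2^{j_S}\qquad\text{for all }S\subsetneq[d],
\end{equation}
with fixed integers $0\le j_S\le\ell$. Let $X$ be one of the classes, and let $x,u\in X$. Corresponding sides of $R(x)$ and $R(u)$ intersect, so they are nested. Put $S=\{i:R_i(u)\supsetneq R_i(x)\}$. If $S\ne[d]$, then $u\in G(x,S,j_S)$, because
$$
\nu^{u,S}(R_S(x))\le\nu^{u,S}(Y_S)\le2^{j_S}.
$$
If $S=[d]$, then in the same way $x\in G(u,\emptyset,j_\emptyset)$. Hence, by~\eqref{E:count} and~\eqref{E:class},
\begin{align*}
m_Y(X)^2&\le2\int_X\sum_{S\subsetneq[d]}m_Y(G(x,S,j_S))\,dm_Y(x)\\
&\le\frac4b\int_X\nu^x(Y)\,dm_Y(x)\le\frac{4t}b\,m_Y(X).
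\end{align*}
Thus $m_Y(X)\le4t/b$, and summation over the classes gives~\eqref{E:rank}.
\end{proof}

\begin{proof}[Proof of~\eqref{E:second}]
For each $x$ select a rectangle $R(x)\ni x$ at which $\Phi(f_R,\Sigma_R)$ is largest. Let $c^{x,\ell}$ be the packings from Lemma~\ref{L:rank}, with constants $C_0\ell^\gamma$. Then
$$
\sum_{\ell\ge1}\frac{c^{x,\ell}}{2C_0\ell^{\gamma+2}}
$$
is a $1$-packing of $R(x)$. From now on $\nu^x$ denotes its count. Given $j\ge0$, use~\eqref{E:rank} with $\ell=2j+\ell_0$, where $\ell_0$ is so large that $2C_0\ell^{\gamma+2}\le2^{\ell/2}$ for all $\ell\ge\ell_0$. We find that, for every point $y$,
$$
m_y\{x:\nu^x(y)\le2^j\}\le C(j+1)^{\gamma+2}\,2^j .
$$
Consequently, the function $\psi(t)=(2+t)\log^{\gamma+4}(2+t)$ satisfies
\begin{equation}\label{E:overlap}
\int\frac{\chi_{R(x)}(y)}{\psi(\nu^x(y))}\,\frac{dx}{|R(x)|}\le C .
\end{equation}

Fix $x$ and a vector $e\ne0$. Write $R=R(x)$, $\nu=\nu^x\chi_R$ and $\sigma=\langle\Sigma e,e\rangle$. For any rectangle $Q$ and $v=\Sigma_Qe$ we have $\langle e,v\rangle^2\le\sigma\langle Wv,v\rangle$ pointwise. Dividing by $\sigma$, averaging over $Q$ and using~\eqref{E:A2}, we obtain
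\begin{equation}\label{E:scalar}
\sigma_Q\,(\sigma^{-1})_Q\le K .
\end{equation}
By the definition of a $1$-packing, $\int\nu\varphi\le\int_RM(\varphi\chi_R)$ for every function $\varphi\ge0$. By~\eqref{E:scalar} and Jensen's inequality, $\sigma_Q\le K\big((\sigma^{1/2})_Q\big)^2$. Hence
\begin{equation}\label{E:moment1}
\int\nu\sigma\le K\int\big(M(\sigma^{1/2}\chi_R)\big)^2\le4^dK\int_R\sigma .
\end{equation}

We also need a crude bound for the second moment. By Buckley's theorem~\cite{Bu}, the norm of the one-parameter dyadic maximal operator on a weighted $L^2$ space is at most a constant times the dyadic $A_2$ characteristic of the weight. Using this in each variable, we see from~\eqref{E:scalar} that $M$ has norm at most $CK^d$ on $L^2(\sigma^{-1})$. Therefore
$$
\int\nu^2\sigma\le\int_RM(\nu\sigma)\le CK^d\Big(\int\nu^2\sigma\Big)^{1/2}\Big(\int_R\sigma\Big)^{1/2},
$$
that is, $\int\nu^2\sigma\le CK^{2d}\int_R\sigma$. Distinguishing the cases $t\le K^{4d}$ and $t>K^{4d}$, we get
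$$
\psi(t)\le C(2+t)\log^{\gamma+4}(eK)+CK^{-2d}t^2 .
$$
Together with~\eqref{E:moment1}, this gives
\begin{equation}\label{E:bump}
(\psi(\nu)\sigma)_R\le CK\log^{\gamma+4}(eK)\,\langle\Sigma_Re,e\rangle .
\end{equation}

Since $\langle f,e\rangle^2\le\Phi(f,\Sigma)\,\sigma$ pointwise, the Cauchy--Schwarz inequality yields
$$
\langle f_R,e\rangle^2\le(\psi(\nu)\sigma)_R\,\Big(\frac{\Phi(f,\Sigma)}{\psi(\nu)}\Big)_R .
$$
The function $\nu$ does not depend on $e$. We may thus insert~\eqref{E:bump} and take the supremum over $e$ to obtain
$$
\Phi(f_{R(x)},\Sigma_{R(x)})\le CK\log^{\gamma+4}(eK)\,\frac1{|R(x)|}\int_{R(x)}\frac{\Phi(f(y),\Sigma(y))}{\psi(\nu^x(y))}\,dy .
$$
Integrating in $x$ and using Fubini's theorem and~\eqref{E:overlap}, we arrive at~\eqref{E:second}.
\end{proof}

Estimates~\eqref{E:first} and~\eqref{E:second} together prove Theorem~\ref{T:embedding} with $\alpha=2d+\gamma+4$.

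\end{document}
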